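\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathbf M}
\newcommand{\wc}{\rightharpoonup}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}
\title[Relaxed Hessian energy and discontinuous biharmonic maps]{The relaxed Hessian energy and everywhere discontinuous biharmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we determine the relaxed Hessian energy for maps from a five-dimensional domain into $S^4$. It is the Hessian energy plus the cost of an optimal branched network joining the topological singularities. It differs from the functional proposed by Hong and Wang, and no other choice of the constant in that functional gives the relaxed energy. The reason is that the least energy of a map of degree $d$ from $\Real^4$ to $S^4$ is strictly subadditive in $d$. Moreover, in every dimension $m\geq 5$, we prove that each non-constant smooth boundary datum has infinitely many weakly biharmonic extensions into $S^4$ which are discontinuous at every point.
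\end{abstract}
\subjclass{35J48, 49J45, 58E20}
\keywords{relaxed energy, biharmonic maps, branched transport, discontinuous weak solutions}
\maketitle

\section{Introduction}

Let $\Omega\subset\Real^m$, $m\geq5$, be a bounded connected open set with smooth boundary, and let $S^4\subset\Real^5$ be the unit sphere, of area $\sigma_4$. The Hessian energy of $u\in W^{2,2}(\Omega,S^4)$ is
\[
\HH(u)=\int_\Omega\abs{\triangle u}^2dx.
\]
We call $u$ weakly biharmonic if it is critical for the variations $(u+s\xi)/\abs{u+s\xi}$ with $\xi\in C_0^\infty(\Omega,\Real^5)$. Given a smooth map $u_0$ from a neighborhood of $\partial\Omega$ to $S^4$, we write $W^{2,2}_{u_0}$ for the set of $u\in W^{2,2}(\Omega,S^4)$ with $u=u_0$ and $\nabla u=\nabla u_0$ on $\partial\Omega$.

Chang, Wang and Yang \cite{CWY} proved that weakly biharmonic maps into spheres are smooth in dimension four. For $m\geq5$ they proved smoothness off a closed $\mathcal H^{m-4}$-null set, provided that the map is stationary. General targets were treated by Wang \cite{W} and Struwe \cite{St}, and minimizers by Hong and Wang \cite{HW} and Scheven \cite{Sc}. For harmonic maps, Rivi\`ere \cite{R} showed that without stationarity a weak solution can be discontinuous everywhere. To our knowledge, no such example was known for biharmonic maps.

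Rivi\`ere's construction rests on the explicit relaxed Dirichlet energy of Bethuel, Brezis and Coron \cite{BBC}; see also \cite{BCL,GMS}. Hong and Wang \cite{HW} found a gap phenomenon for $\HH$ when $m=5$, and introduced the analogous functional
\[
\HH_1(u)=\HH(u)+16\sigma_4L(u),
\]
where $L(u)$ is the length of a minimal connection of the singularities of $u$. Hong and Yin \cite{HY} pointed out that it is not known whether $\HH_1$ is the relaxed energy. They worked instead with the following abstract definition, and constructed a partially regular minimizer by approximation.

\begin{defn}
Suppose that $u_0\in C^\infty(\overline\Omega,S^4)$. The relaxed energy of $u\in W^{2,2}_{u_0}$ is
\[
F(u)=\inf\Big\{\liminf_{i\to\infty}\HH(u_i)\ \Big|\ u_i\in W^{2,2}_{u_0}\cap C^\infty(\overline\Omega),\ u_i\wc u\mbox{ in }W^{2,2}\Big\}.
\]
\end{defn}

To compute $F$, one has to know how much energy a bubble carries. We identify $\Real^4\cup\{\infty\}$ with $S^4$ by stereographic projection.

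\begin{defn}
For $d\in\mathbb Z$, set
\[
E(d)=\inf\Big\{\int_{\Real^4}\abs{\triangle\phi}^2dy\ \Big|\ \phi\in W^{2,2}(S^4,S^4),\ \deg\phi=d\Big\}.
\]
\end{defn}

Angelsberg \cite{A2} found a homotopically non-trivial critical point of this integral. Our first result treats every degree.

\begin{thm}\label{thm:1}
For every $d$, the infimum $E(d)$ is attained by a smooth biharmonic map. We have $E(\pm1)=24\sigma_4$ and
\begin{equation}\label{strict}
E(d+d')<E(d)+E(d')\qquad\mbox{for all }d,d'\neq0.
\end{equation}
In particular, $16\sigma_4\abs d<E(d)<24\sigma_4\abs d$ for $\abs d\geq2$.
\end{thm}

Thus biharmonic bubbles attract each other. This is in contrast with the Dirichlet energy of maps $S^2\to S^2$, whose minimum is exactly $8\pi\abs d$. The value of $E(1)$ comes from Hersch's balancing argument \cite{He}, which Xu and Yang \cite{XY} used for the Paneitz energy. The proof of (\ref{strict}) is a gluing argument in the spirit of Brezis and Coron \cite{BC}.

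Put $k=m-4$, and let $\omega$ be the volume form of $S^4$, normalized by $\int\omega=1$. We extend all maps of $W^{2,2}_{u_0}$ by $u_0$ to a slightly larger domain $\Omega'\supset\overline\Omega$. In $\Omega'$ we define a $k$-current $J(u)$ and its boundary $S(u)$ by
\[
J(u)(\alpha)=\int u^*\omega\wedge\alpha,\qquad S(u)=\partial J(u).
\]
The current $S(u)$ records the topological singularities of $u$, and it vanishes wherever $u$ is smooth. When $m=5$ and $u_0$ is smooth on $\overline\Omega$, we have $L(u)=\sup\{S(u)(\xi):\abs{\nabla\xi}\leq1\mbox{ in }\Omega\}$.

\begin{defn}
If $T$ is an integer rectifiable $k$-current, carried by $M$ with multiplicity $\theta$, set $\MM_E(T)=\int_ME(\theta)\,d\mathcal H^k$. For $u,v\in W^{2,2}_{u_0}$, set
\[
\LL(u,v)=\inf\big\{\MM_E(T)\ \big|\ \spt T\subset\overline\Omega,\ \partial T=S(u)-S(v)\big\}.
\]
\end{defn}

The second result gives the explicit form of $F$, and answers the question of \cite{HW,HY} in the negative.

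\begin{thm}\label{thm:2}
Let $m=5$ and $u_0\in C^\infty(\overline\Omega,S^4)$. Then
\begin{equation}\label{formula}
F(u)=\HH(u)+\LL(u,u_0)\qquad\mbox{for all }u\in W^{2,2}_{u_0}.
\end{equation}
Moreover, $F(u)>\HH_1(u)$ whenever $L(u)>0$, and there is no constant $c$ such that $F=\HH+cL$.
\end{thm}

Because of (\ref{strict}), $\LL$ is a branched transport cost in the sense of \cite{X}. For instance, the cheapest way to join a singularity of degree $2$ to two singularities of degree $-1$ which are close to each other is shaped like a Y, not like a V. Non-linear connection costs also occur for Hopf singularities \cite{HR}. For $m\geq6$ we prove the inequality $\geq$ in (\ref{formula}), but not the equality.

Our main application holds in all dimensions $m\geq5$.

\begin{thm}\label{thm:3}
Let $m\geq5$, and suppose that $W^{2,2}_{u_0}$ contains no constant map. For every $\varepsilon>0$ there is a weakly biharmonic map $u\in W^{2,2}_{u_0}$ with
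\[
\HH(u)\leq\min_{W^{2,2}_{u_0}}\HH+\varepsilon
\]
whose essential range on every ball $B\subset\Omega$ is the whole of $S^4$. Consequently, $W^{2,2}_{u_0}$ contains infinitely many weakly biharmonic maps which are discontinuous at every point of $\overline\Omega$.
\end{thm}

Hence weakly biharmonic maps have no partial regularity in any supercritical dimension, even if their energy is arbitrarily close to the minimum. Composition with $S^4\subset S^n$ gives everywhere discontinuous biharmonic maps into $S^n$ for all $n\geq4$. We do not treat constant boundary data; for harmonic maps with constant trace, see the recent work of Ziener \cite{Z}.

The plan of inserting cheap dipoles and then minimizing a relative relaxed energy is due to Rivi\`ere \cite{R}; see also \cite{BBC,P}. For $\HH$, neither natural multiple of $L$ is suitable for this plan. The dipoles cost almost $24\sigma_4$ per unit length, which is more than $\HH_1$ pays for them. On the other hand, $\HH+24\sigma_4L$ is not weakly lower semicontinuous, by Theorems \ref{thm:1} and \ref{thm:2}. The cost $\LL$ meets both requirements.

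The rest of the paper has three sections. In Section 2, we compute the energy of a dipole to first order and prove Theorem \ref{thm:1}. In Section 3, we establish lower semicontinuity and prove Theorem \ref{thm:2}. In Section 4, we study minimizers of the relative relaxed energy and prove Theorem \ref{thm:3}.

\section{Biharmonic spheres and the energy of a dipole}

For $\phi\in W^{2,2}(S^4,S^4)$ we write
\begin{equation}\label{paneitz}
\EE(\phi)=\int_{\Real^4}\abs{\triangle\phi}^2=\int_{\Real^4}\abs{\nabla^2\phi}^2=\int_{S^4}\big(\abs{\triangle_{S^4}\phi}^2+2\abs{\nabla_{S^4}\phi}^2\big).
\end{equation}
This is the Paneitz energy, which is conformally invariant. Smooth maps are dense in $W^{2,2}(S^4,S^4)$, and $\deg\phi=\int\phi^*\omega$. In any dimension, a map into $S^4$ satisfies $u\cdot\triangle u=-\abs{\nabla u}^2$, and therefore
\begin{equation}\label{pointwise}
\abs{\triangle u}^2\geq\abs{\nabla u}^4\geq16\sigma_4\abs{u^*\omega}.
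\end{equation}

If $\phi$ is smooth on $S^4$ and $p=\phi(\infty)$, then
\begin{equation}\label{expansion}
\phi(y)=p+\sum_{i=1}^4A_i\frac{y_i}{\abs y^2}+O(\abs y^{-2})\qquad\mbox{as }\abs y\to\infty,
\end{equation}
with $A_i\in T_pS^4$, and the expansion may be differentiated. Fix $\chi\in C_0^\infty(B_2)$ with $\chi=1$ on $B_1$. For large $\rho$, let $\phi_\rho$ be the normalization of $p+\chi(y/\rho)(\phi-p)$. It has the same degree as $\phi$, and
\begin{equation}\label{trunc}
\abs{\nabla^j(\phi_\rho-p)}\leq C_j(1+\abs y)^{-1-j},\qquad \EE(\phi_\rho)=\EE(\phi)+O(\rho^{-2}).
\end{equation}

\begin{lem}\label{lem:E}
The function $E$ is even and subadditive, and $E(d)\geq16\sigma_4\abs d$. A smooth map of non-zero degree has mean value zero on $S^4$ after composition with a suitable orientation preserving conformal map. Finally, $E(d)\geq E(1)=24\sigma_4$ for $d\neq0$.
\end{lem}

\begin{proof}
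A reflection shows that $E$ is even. For subadditivity, truncate two smooth maps, rotate them to have the same value at infinity, and place them side by side. The lower bound is (\ref{pointwise}).

Let $\gamma_b$, $b\in B^5$, be the standard family of conformal maps of $S^4$, which concentrate at $b_0$ as $b\to b_0\in S^4$. The mean value of $\phi\circ\gamma_b$ extends continuously to $\overline{B^5}$ with boundary values $\phi$. If $\deg\phi\neq0$, it must vanish somewhere. The first non-zero eigenvalue of $\triangle_{S^4}^2-2\triangle_{S^4}$ is $24$, so (\ref{paneitz}) gives $\EE(\phi)\geq24\sigma_4$. Equality holds for the identity.
\end{proof}

We will use the projection method of Hardt and Lin \cite{HL}, in the second order form of \cite{HW}. For $a\in B_{1/2}\subset\Real^5$, let $P_a:\Real^5\setminus\{a\}\to S^4$ be the radial projection from $a$. It is the identity on $S^4$, and $\abs{\nabla^jP_a(y)}\leq C_j\abs{y-a}^{-j}$. Since $\abs{y-a}^{-4}$ is locally integrable in $a$, a smooth $\Real^5$-valued map $U$ satisfies
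\begin{equation}\label{proj}
\int_{B_{1/2}}\int_A\abs{\nabla^2(P_a\circ U)}^2dx\,da\leq C\int_A\big(\abs{\nabla^2U}^2+\abs{\nabla U}^4\big)dx
\end{equation}
for every measurable set $A$. By approximation and Fatou's lemma, this also holds for $U\in W^{2,2}\cap L^\infty$ and open $A$. In that case $P_a\circ U\in W^{2,2}$ for almost every $a$.

\begin{lem}\label{lem:conc}
Let $G\subset\Real^4$ be open, and let $\phi_i\wc\phi$ in $W^{2,2}_{loc}(G,S^4)$. Let $\tau_i=\sum_xd_{i,x}\delta_x$ be finite sums with integer weights. Suppose that the measures $\abs{\nabla^2\phi_i}^2dy+\sum_xE(d_{i,x})\delta_x$ have bounded mass and converge weakly to $\mu$. Then, along a subsequence,
\[
\phi_i^*\omega+\tau_i\wc\phi^*\omega+\sum_xd_x\delta_x,\qquad
\mu\geq\abs{\nabla^2\phi}^2dy+\sum_xE(d_x)\delta_x,
\]
where the sum is finite and $d_x\in\mathbb Z$.
\end{lem}

\begin{proof}
The number of atoms of $\tau_i$ and their weights are bounded. By subadditivity, merging atoms does not increase their cost, so it suffices to consider $\tau_i=0$. The convergence of the Jacobians to a limit of the stated form is then a known property of bounded sequences in $W^{1,4}(G,S^4)$; see \cite[Appendix E]{BCL} or \cite{GMS}. Since $\mu\geq\abs{\nabla^2\phi}^2dy$, we only have to prove $\mu(\{x\})\geq E(d_x)$.

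Take $x=0$ and $A_r=B_{2r}\setminus\overline{B_r}$. Then $\varepsilon_r=\mu(\overline{A_r})\to0$ as $r\to0$. Let $c_i\in S^4$ be nearest to the mean of $\phi_i$ on $A_r$, and set $U_i=c_i+\chi(y/r)(\phi_i-c_i)$. By (\ref{pointwise}) and the Poincar\'e inequality, for small $r$,
\[
\limsup_{i\to\infty}\int_{A_r}\abs{\nabla^2U_i}^2+\abs{\nabla U_i}^4\leq C\varepsilon_r^{1/2}.
\]
By (\ref{proj}), we can choose $a_i$ so that the Hessian of $\tilde\phi_i=P_{a_i}\circ U_i$ obeys the same bound on $A_r$. This map equals $\phi_i$ on $B_r$ and is constant outside $B_{2r}$. By (\ref{pointwise}), its degree differs from $\int\chi(y/r)\phi_i^*\omega$ by at most $C\varepsilon_r^{1/2}+o(1)$. Hence the degree is $d_0$ for small $r$ and large $i$. It follows that $E(d_0)\leq\mu(\overline{B_r})+C\varepsilon_r^{1/2}$, and we let $r\to0$.
\end{proof}

The next lemma is used in the proofs of all three theorems, and in it we also allow $k=0$. Write $x=(y,z)\in\Real^4\times\Real^k$. If $k\geq1$, let $D=\{0\}\times\{\abs z<\ell\}$ and $g(z)=(\ell^2-\abs z^2)/\ell$. If $k=0$, let $D=\{0\}$, $\abs D=1$ and $g=1$. For some $c>0$, set
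\[
K=\{(y,z)\mid (0,z)\in D,\ \abs y\leq c\,g(z)\}.
\]

\begin{lem}\label{lem:dipole}
Let $\phi:S^4\to S^4$ be a smooth biharmonic map with expansion (\ref{expansion}). Let $u$ be a $W^{2,2}$ map into $S^4$ defined near $\overline K$. Suppose that $u=Rp$ on $K$, where $R:K\to SO(5)$ is smooth and $\abs{\nabla^jR}\leq C_jg^{-j}$ for all $j$. Set
\[
b(z)=\sum_{i=1}^4R(0,z)A_i\cdot\partial_{y_i}u(0,z).
\]
For small $\eta>0$, define $v_\eta=R\,\phi_\rho(y/\lambda)$ on $K$ and $v_\eta=u$ elsewhere, where $\rho=\eta^{-2/3}$ and $\lambda=\eta g(z)$. Then $v_\eta\in W^{2,2}$, and
\begin{equation}\label{dipole}
\int\abs{\triangle v_\eta}^2-\abs{\triangle u}^2\leq\EE(\phi)\abs D-16\pi^2\eta\int_Dg\,b\,dz+C\eta^{4/3},
\end{equation}
with $C$ independent of $\eta$.
\end{lem}

\begin{proof}
{\bf Step one.} We show that every antisymmetric $5\times5$ matrix $\Lambda$ satisfies
\begin{equation}\label{moment}
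\int_{\Real^4}\triangle\phi\cdot\Lambda\partial_i\phi\,dy=-4\pi^2A_i\cdot\Lambda p.
\end{equation}
Let $f=y_i\chi(y/r)$. The field $f\Lambda\phi$ is tangent to $S^4$ along $\phi$, so
\[
0=\int\triangle\phi\cdot\triangle(f\Lambda\phi)=2\int\triangle\phi\cdot\Lambda(\nabla f\cdot\nabla\phi)+\int\triangle f\ \triangle\phi\cdot\Lambda\phi.
\]
As $r\to\infty$, the first integral on the right tends to the left side of (\ref{moment}). The function $\triangle f$ is $O(1/r)$ and is supported in $B_{2r}\setminus B_r$. By (\ref{expansion}), the last integral is therefore
\[
\sum_j(A_j\cdot\Lambda p)\int\triangle f\ \triangle\partial_j\log\abs y\,dy+O(1/r)=8\pi^2A_i\cdot\Lambda p+O(1/r).
\]
Here we used $\triangle^2\log\abs y=-8\pi^2\delta_0$. This proves (\ref{moment}).

{\bf Step two.} Write $v_\eta=u+Rw$ with $w=\phi_\rho(y/\lambda)-p$. The function $w$ is supported in $\{\abs y\leq2\eta^{1/3}g\}$. By (\ref{trunc}),
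\begin{equation}\label{wbound}
\abs{\nabla_y^i\nabla_z^jw}\leq C_{ij}\,g^{-j}\lambda(\lambda+\abs y)^{-1-i}.
\end{equation}
For fixed $\eta$, it follows that $Rw$ is smooth off $\partial D$, with $\abs{\nabla^j(Rw)}\leq C_{j,\eta}\dist(\cdot,\partial D)^{-j}$. Since $\partial D$ has codimension five, $Rw\in W^{2,2}$. For the same reason, we may integrate by parts without a contribution from $\partial D$. This gives
\[
\abs{\int\triangle u\cdot\triangle(Rw)}=\abs{\int\triangle^2u\cdot Rw}\leq C\int g^{-4}\abs w\leq C\eta^4\rho^3=C\eta^2.
\]

{\bf Step three.} Let $\Lambda_i(z)=(R^T\partial_{y_i}R)(0,z)$. These matrices are antisymmetric, and $\abs{\Lambda_i}\leq C/g$. By (\ref{wbound}),
\[
R^T\triangle(Rw)=\triangle_yw+2\sum_i\Lambda_i\partial_{y_i}w+h,\qquad \abs h\leq\frac{C\lambda}{g^2(\lambda+\abs y)}.
\]
For fixed $z$, integration over the support of $w$ yields
\[
\int\big(g^{-2}\abs{\nabla_yw}^2+\abs h^2+\abs h\abs{\triangle_yw}\big)dy\leq C\eta^2\log\rho.
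\]
We also have $\int\abs{\triangle_yw}^2dy=\EE(\phi)+O(\eta^{4/3})$. The remaining cross term is
\[
4\lambda\sum_i\int\triangle\phi_\rho\cdot\Lambda_i\partial_i\phi_\rho\,dy=-16\pi^2\lambda\sum_iA_i\cdot\Lambda_ip+O(\eta/\rho),
\]
by (\ref{moment}) and (\ref{trunc}). Since $\Lambda_ip=R^T\partial_{y_i}u$, the last sum is $b(z)$. Integrating in $z$ and adding Step two, we obtain (\ref{dipole}).
\end{proof}

For $q,q'\in S^4$ with $q'\neq-q$, let $Q(q,q')\in SO(5)$ be the rotation in the plane of $q$ and $q'$ which takes $q$ to $q'$. It depends smoothly on $(q,q')$.

\begin{lem}\label{lem:sign}
Suppose that $u$ is smooth near $0$ and $\nabla_yu(0)\neq0$. Let $\phi$ be smooth and non-constant. After composing $\phi$ with an orientation preserving conformal map of $S^4$, we can choose a smooth $R$ near $0$ such that $u=Rp$ and $b(0)>0$.
\end{lem}

\begin{proof}
Move to infinity a point at which $d\phi\neq0$, so that some $A_j\neq0$. Choose $R_0\in SO(5)$ such that $R_0p=u(0)$ and the matrix $M_{ij}=R_0A_j\cdot\partial_{y_i}u(0)$ is non-zero. Put $R(x)=Q(u(0),u(x))R_0$. If we replace $\phi(y)$ by $\phi(Oy)$ with $O\in SO(4)$, then $b(0)$ becomes $\operatorname{tr}(OM)$. The group $SO(4)$ spans the space of all $4\times4$ matrices and contains $-I$. So this trace is positive for some $O$.
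\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
A map which attains $E(d)$ is weakly biharmonic in every stereographic chart, and so is smooth on $S^4$ by \cite{CWY}. If $E(d)$ and $E(d')$ are attained and $d,d'\neq0$, we apply Lemmas \ref{lem:dipole} and \ref{lem:sign} with $k=0$ to the two minimizers. For small $\eta$, the map $v_\eta$ has degree $d+d'$ and energy less than $E(d)+E(d')$. Thus (\ref{strict}) holds whenever both terms on its right side are attained.

Now let $d\neq0$. By Lemma \ref{lem:E}, there is a smooth minimizing sequence $\phi_i$ with mean value zero. Its weak limit $\phi$, taken along a subsequence, has mean value zero and so is not constant. Let $d_1=\deg\phi$. Choose the pole of the stereographic projection at a point where the energy does not concentrate. Lemma \ref{lem:conc} gives $d=d_1+\sum d_x$ and
\[
E(d)\geq\EE(\phi)+\sum E(d_x)\geq E(d_1)+E(d-d_1)\geq E(d).
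\]
Hence $\phi$ attains $E(d_1)$, and $d_1\neq0$ because $E(0)=0<\EE(\phi)$.

Suppose that $d_1\neq d$. The same argument, applied to $d-d_1$, gives $d_2\neq0$ such that $E(d_2)$ is attained and
\[
E(d)=E(d_1)+E(d_2)+E(d-d_1-d_2)>E(d_1+d_2)+E(d-d_1-d_2)\geq E(d).
\]
This is impossible. So every $E(d)$ is attained, and (\ref{strict}) holds in general. For $d\neq0$ it gives $E(d)>E(2d)/2\geq16\sigma_4\abs d$, and for $\abs d\geq2$ it gives $E(d)<\abs dE(1)$.
\end{proof}

\section{Lower semicontinuity and the explicit form of the relaxed energy}

By Lemma \ref{lem:E}, $\MM_E$ is subadditive and comparable to the mass $\MM$. In particular, $\LL$ is symmetric and satisfies the triangle inequality.

Let $\mathcal R$ be the class of $v\in W^{2,2}_{u_0}$ which equal $u_0$ near $\partial\Omega$ and are smooth outside a closed $(m-5)$-dimensional submanifold $\Sigma\subset\Omega$, with $\abs{\nabla^jv}\leq C_j\dist(\cdot,\Sigma)^{-j}$ near $\Sigma$. For such a map, Stokes' theorem shows that $S(v)$ is integration over $\Sigma$, with multiplicity the degree of $v$ on small normal spheres.

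We write $[D]$ for integration over the oriented disc $D$. In Lemma \ref{lem:dipole}, suppose that $u$ is smooth near $\overline D$, or that $m=5$ and $u\in\mathcal R$. A small normal sphere of $\partial D$ crosses $D$ once, and there $v_\eta$ differs from $u$ by the insertion of $\phi$. Hence, for a suitable orientation of $D$,
\begin{equation}\label{charge}
S(v_\eta)=S(u)+(\deg\phi)\,\partial[D].
\end{equation}

We also note that every compactly supported integer rectifiable current $T$ satisfies
\begin{equation}\label{disc}
\partial T=d\,\partial[D]\quad\Longrightarrow\quad\MM_E(T)\geq E(d)\abs D.
\end{equation}
Indeed, by the constancy theorem, the orthogonal projection of $T$ onto the plane of $D$ is $d[D]$. Almost every slice of $T$ over $D$ therefore has total multiplicity $d$. The claim follows from subadditivity and the coarea formula.

The next lemma combines (\ref{proj}) with the coarea argument of Almgren, Browder and Lieb \cite{ABL}.

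\begin{lem}\label{lem:density}
The function $\LL$ is finite. For each $u\in W^{2,2}_{u_0}$ there are $v_j\in\mathcal R$ such that $v_j\to u$ in $W^{2,2}$ and $\LL(v_j,u)\to0$.
\end{lem}

\begin{proof}
Fix a smooth map $U_0:\overline\Omega\to\Real^5$ which equals $u_0$ near $\partial\Omega$. Extend $u-U_0$ by zero, push it into $\Omega$ by diffeomorphisms close to the identity, and mollify. This gives uniformly bounded maps $U_j\in U_0+C_0^\infty(\Omega,\Real^5)$ which converge to $u$ in $W^{2,2}\cap W^{1,4}$. Let $G_j=\{\abs{U_j}<3/4\}$. Since $\abs{G_j}\to0$, we may pass to a subsequence such that
\begin{equation}\label{sums}
\sum_{j\geq0}\Big(\int_{G_j}\abs{\nabla^2U_j}^2+\abs{\nabla U_j}^4+\int_\Omega\abs{U_{j+1}-U_j}\big(\abs{\nabla U_j}+\abs{\nabla U_{j+1}}\big)^4\Big)<\infty.
\end{equation}

For almost every $a\in B_{1/2}$, all the maps $v_j=P_a\circ U_j$ belong to $\mathcal R$, by Sard's theorem. By (\ref{proj}) and (\ref{sums}), $\int_{G_j}\abs{\nabla^2v_j}^2\to0$ for almost every $a$. As $P_a$ is smooth on $\{\abs y\geq3/4\}$, we conclude that $v_j\to u$ in $W^{2,2}$. In particular $S(v_j)\wc S(u)$.

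Consider the homotopy $(1-s)U_j+sU_{j+1}$ on $\Omega\times[0,1]$. For almost every $a$, the preimage of $a$ is a compact oriented $k$-manifold. With a suitable orientation, its projection $T_j$ to $\Omega$ satisfies $\partial T_j=S(v_{j+1})-S(v_j)$. The coarea formula gives
\[
\int_{B_{1/2}}\MM(T_j)\,da\leq C\int_\Omega\abs{U_{j+1}-U_j}\big(\abs{\nabla U_j}+\abs{\nabla U_{j+1}}\big)^4.
\]
So $\sum_j\MM(T_j)<\infty$ for almost every $a$. The current $\sum_{i\geq j}T_i$ is then integer rectifiable, with boundary $S(u)-S(v_j)$. Thus $\LL(v_j,u)\to0$. Taking $j=0$, we see that $u$ is at finite distance from $P_a\circ U_0$ for almost every $a$. Since $U_0$ does not depend on $u$, $\LL$ is finite.
\end{proof}

\begin{prop}\label{prop:lsc}
The infimum in the definition of $\LL$ is attained. For $v\in W^{2,2}_{u_0}$ and $0\leq t\leq1$, the functional $\HH+t\LL(\cdot,v)$ is sequentially weakly lower semicontinuous on $W^{2,2}_{u_0}$.
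\end{prop}

\begin{proof}
Let $u_i\wc u$. Let $T_i$ be integer rectifiable currents in $\overline\Omega$, with bounded mass and $\partial T_i=S(v)-S(u_i)$. We will find an integer rectifiable $T$ in $\overline\Omega$ with $\partial T=S(v)-S(u)$ and
\begin{equation}\label{lsc}
\HH(u)+\MM_E(T)\leq\liminf_{i\to\infty}\big(\HH(u_i)+\MM_E(T_i)\big).
\end{equation}
This gives attainment, by taking $u_i=u$, and it gives the case $t=1$. The other cases are convex combinations of $t=0$ and $t=1$. On $W^{2,2}_{u_0}$, $\HH(u)$ and $\int_\Omega\abs{\nabla^2u}^2$ differ by a constant, so we may use the latter in (\ref{lsc}).

The currents $C_i=J(u_i)+T_i-J(v)$ are cycles of bounded mass in $\overline\Omega$. Pass to a subsequence which realizes the lower limit in (\ref{lsc}). By the compactness theorem for normal currents, we may assume that $C_i\to C$ in the flat norm $\mathbf F$, and that
\[
\sum_i\big(\mathbf F(C_i-C)+\|u_i-u\|_{L^2}\big)<\infty.
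\]
We may also assume that the measures $\mu_i=\abs{\nabla^2u_i}^2dx+E(\theta_i)\mathcal H^k\llcorner M_i$ converge weakly in $\Omega'$ to a measure $\mu$. Set $T=C+J(v)-J(u)$. This is a real flat chain of finite mass in $\overline\Omega$, and it has the required boundary.

Fix an orthogonal projection $\pi:\Real^m\to\Real^k$. By the slicing theory of \cite[4.3]{F}, the following holds for almost every $z$. The slices $\langle C_i,\pi,z\rangle$ converge to $\langle C,\pi,z\rangle$, and $u_i\to u$ in $L^2$ on the $4$-plane $\pi^{-1}(z)$. Also, the slice of $J(u_i)$ is the Jacobian of the restriction of $u_i$ to this plane, and the slice of $T_i$ is a finite sum of atoms with integer weights.

Let $\mu_{i,z}$ be the measure which Lemma \ref{lem:conc} associates with these restrictions and atoms. By Fubini's theorem and the coarea formula, $\int\mu_{i,z}\,dz\leq\mu_i$. Take $0\leq f\in C_0(\Omega')$ and $\delta>0$. By Fatou's lemma, $\liminf_i\int(f+\delta)\,d\mu_{i,z}$ is finite for almost every $z$. Apply Lemma \ref{lem:conc} along a subsequence which realizes this lower limit. We find that $\langle T,\pi,z\rangle=\sum d_x\delta_x$ is a finite sum with integer weights, and that
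\begin{equation}\label{slice}
\sum_xf(x)E(d_x)\leq\liminf_{i\to\infty}\int(f+\delta)\,d\mu_{i,z}.
\end{equation}

White's theorem \cite{Wh} states that a flat chain of finite mass is rectifiable if almost all its zero-dimensional slices by coordinate projections are rectifiable. Hence $T$ is rectifiable. Its multiplicity $\theta$ is an integer, because the weights of its slices are integers. Let $M$ carry $T$, and let $j_\pi$ be the Jacobian of $\pi$ on $M$. Integrating (\ref{slice}) in $z$ and letting $\delta\to0$, we get
\[
\mu\geq E(\theta)\,j_\pi\,\mathcal H^k\llcorner M.
\]
The supremum of $j_\pi$ over a countable dense set of projections is $1$. So $\mu\geq E(\theta)\mathcal H^k\llcorner M$. We also have $\mu\geq\abs{\nabla^2u}^2dx$, and these two lower bounds are mutually singular. Thus $\mu$ dominates their sum. All the $\mu_i$ agree outside $\overline\Omega$, so (\ref{lsc}) follows.
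\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Smooth maps satisfy $\LL(\cdot,u_0)=0$. So Proposition \ref{prop:lsc} gives $F(u)\geq\HH(u)+\LL(u,u_0)$, for every $m\geq5$. For the converse we follow the dipole removing scheme of \cite{BBC}. A diagonal argument shows that $F$ is lower semicontinuous. By Lemma \ref{lem:density}, we may therefore assume that $u\in\mathcal R$. Since $m=5$, such a map has finitely many singular points.

{\bf Step one.} Let $\delta>0$. We claim that there is an integral polyhedral chain $T$ in $\Omega$ with
\[
\partial T=-S(u),\qquad\MM_E(T)\leq\LL(u,u_0)+\delta.
\]
Start with an optimal current, which is an integral current. Push it into $\Omega$ by a diffeomorphism close to the identity which fixes the singular points. By \cite[4.2.20]{F}, the image of the result under a $C^1$ diffeomorphism is arbitrarily close to an integral polyhedral chain, in mass and in boundary mass. The diffeomorphism can be taken uniformly close to the identity, with Lipschitz constant close to $1$. The two boundaries are integral $0$-chains, so they coincide. Finitely many short segments restore the boundary $-S(u)$, and the claim follows.

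Subdivide so that $T=\sum d_e[D_e]$, where the open segments $D_e$ are disjoint and contain no singular point and no vertex.

{\bf Step two.} Fix a segment $D=D_e$. If $c$ is small, then $\abs{\nabla^ju}\leq C_jg^{-j}$ and $\abs{u(y,z)-u(0,z)}\leq1$ on $K$. Moreover, the sets $K$ belonging to different segments are disjoint. Let $\phi$ be a minimizer of degree $\pm d_e$, with the sign chosen so that (\ref{charge}) adds $d_e\,\partial[D_e]$ to $S(u)$. Define $R(0,z)$ by
\[
\partial_zR=(\partial_zu\otimes u-u\otimes\partial_zu)R,\qquad R(0,0)p=u(0,0),
\]
and set $R(y,z)=Q(u(0,z),u(y,z))R(0,z)$. This $R$ satisfies the hypotheses of Lemma \ref{lem:dipole}.

Apply that lemma on every segment. We obtain maps $v_\eta\in\mathcal R$ with $S(v_\eta)=0$ and
\[
\HH(v_\eta)\leq\HH(u)+\MM_E(T)+C\eta.
\]
They differ from $u$ on sets whose measure tends to zero, so $v_\eta\wc u$.

{\bf Step three.} Fix $\eta$, and let $x_0$ be a singular point of $v=v_\eta$. It has degree zero. For some $r_i\to0$, the maps $v(x_0+r_i\,\cdot)$ converge smoothly on $\overline{B_3}\setminus B_1$ to a map $v_\infty$ of degree zero. Choose a smooth $w:\overline{B_3}\to S^4$ which equals $v_\infty$ outside $B_2$. On $B_3\setminus B_2$, interpolate between $w$ and $v(x_0+r_i\,\cdot)$ with a cut-off function, and normalize. Scaling back, we have replaced $v$ on $B_{3r_i}(x_0)$ by a smooth map with energy $O(r_i)$. Thus $v_\eta$ is a strong limit of smooth maps, and $F(v_\eta)\leq\HH(v_\eta)$. Letting $\eta\to0$ and then $\delta\to0$ proves (\ref{formula}).

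Finally, suppose that $L(u)>0$, and let $T$ be optimal for $\LL(u,u_0)$. By Theorem \ref{thm:1},
\[
\LL(u,u_0)=\MM_E(T)>16\sigma_4\MM(T)\geq16\sigma_4L(u).
\]
Next, apply Lemma \ref{lem:dipole} to $u_0$ on a short segment $D\subset\Omega$. For $d=1,2$, this gives a map $v$ with $S(v)=d\,\partial[D]$. It has $L(v)=d\abs D$, and $\LL(v,u_0)=E(d)\abs D$ by (\ref{disc}). An identity $F=\HH+cL$ would force $E(2)=2c=2E(1)$, contrary to (\ref{strict}).
\end{proof}

\section{Partial regularity and everywhere discontinuous biharmonic maps}

In this section $m\geq5$ is arbitrary, and $W^{2,2}_{u_0}$ contains no constant map. The set $W^{2,2}_{u_0}$ is not empty, since it contains the maps $P_a\circ U_0$ from the proof of Lemma \ref{lem:density}.

\begin{defn}
Let $0\leq t\leq1$. A map $u\in W^{2,2}_{u_0}$ is $t$-stable if
\[
\HH(u)\leq\HH(w)+t\LL(w,u)\qquad\mbox{for all }w\in W^{2,2}_{u_0}.
\]
It is almost analytic if it is real analytic on a connected open subset of $\Omega$ of full measure.
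\end{defn}

An almost analytic map in $W^{2,2}_{u_0}$ cannot be constant on a ball. So every ball contains a point near which the map is smooth and at which its gradient does not vanish.

\begin{lem}\label{lem:weak}
Every $t$-stable map is weakly biharmonic.
\end{lem}

\begin{proof}
For $\xi\in C_0^\infty(\Omega,\Real^5)$ and small $s$, define $\Psi_s:\Omega\times S^4\to S^4$ by $\Psi_s(x,q)=(q+s\xi(x))/\abs{q+s\xi(x)}$. By the homotopy formula, $\Psi_s^*\omega-\Psi_0^*\omega=d\beta$ for a smooth $3$-form $\beta$ supported over $\spt\xi$. Pull-back of $3$-forms by the $W^{1,4}$ map $x\mapsto(x,u(x))$ commutes with $d$. Hence $u_s=\Psi_s(\cdot,u)$ has $S(u_s)=S(u)$, and so $\HH(u)\leq\HH(u_s)$.
\end{proof}

We need the following regularity theorem of Struwe \cite{St}. There is $\varepsilon_0>0$ such that a weakly biharmonic map is smooth near $x_0$ if
\begin{equation}\label{morrey}
s^{4-m}\int_{B_s(x)}\abs{\nabla^2u}^2+\abs{\nabla u}^4\leq\varepsilon_0
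\end{equation}
for all balls $B_s(x)$ in some neighborhood of $x_0$. In \cite{St}, stationarity serves only to derive (\ref{morrey}). The theorem is used in this same form in \cite{HY}.

\begin{prop}\label{prop:reg}
Let $v\in\mathcal R$ and $0\leq t\leq1$. Then $\HH+t\LL(\cdot,v)$ has a minimizer in $W^{2,2}_{u_0}$. Every minimizer is $t$-stable and almost analytic.
\end{prop}

\begin{proof}
A minimizer $u$ exists by Proposition \ref{prop:lsc}. It is $t$-stable by the triangle inequality, and hence weakly biharmonic. Let $T$ be optimal for $\LL(u,v)$, and set
\[
V=tE(\theta)\mathcal H^k\llcorner M,\qquad\mu=\abs{\triangle u}^2dx+V.
\]
If $\Phi$ is the flow of a vector field with compact support in $\Omega\setminus\spt S(v)$, then the pair $(u\circ\Phi^{-1},\Phi_\#T)$ is a competitor. So the first variations of $\HH(u)$ and of the varifold $V$ add up to zero for such fields.

The monotonicity formula for biharmonic maps \cite{CWY,A1} and the one for $k$-varifolds \cite[\S17]{Si} are obtained in the same way. One evaluates the first variation on $\psi(\abs x/\tau)x$, multiplies by $\tau^{-k-1}$, and integrates in $\tau$. We may therefore add the two formulas. Consider balls centered at a point of $\Omega\setminus\spt S(v)$, which we take as the origin. Put $Z=\nabla u+\abs x\partial_r\nabla u$ and
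\[
\sigma(r)=r^{-k}\mu(B_r)+\beta(r),\qquad
\beta(r)=r^{3-m}\int_{\partial B_r}\big(2Z\cdot\nabla u+2\abs{\nabla u}^2-4\abs{\partial_ru}^2\big).
\]
We drop the non-negative term contributed by $V$. For almost all $\rho<r$ with $B_r\subset\Omega\setminus\spt S(v)$, we obtain
\begin{equation}\label{mono}
\sigma(r)-\sigma(\rho)\geq4\int_{B_r\setminus B_\rho}\abs x^{2-m}\big(\abs Z^2+(m-2)\abs{\partial_ru}^2\big)dx.
\end{equation}

We now argue as in \cite{St} and \cite[Section 2]{HY}. Suppose that $B_{4R}(x_0)\subset\Omega\setminus\spt S(v)$ and $\mu(B_{4R}(x_0))\leq\varepsilon R^k$, where $\varepsilon<1$. By (\ref{pointwise}) and the interior $L^2$ estimate for the Laplacian,
\[
R^{-k}\int_{B_{3R}(x_0)}\abs{\nabla^2u}^2+R^{-2}\abs{\nabla u}^2\leq C\varepsilon^{1/2}.
\]
Center (\ref{mono}) at a Lebesgue point $x\in B_R(x_0)$ of $\abs{\nabla^2u}^2+\abs{\nabla u}^2$. We can choose $r\in(R,2R)$ with $\sigma(r)\leq C\varepsilon^{1/2}$, and radii $\rho_j\to0$ with $\beta(\rho_j)\to0$. Hence the integral in (\ref{mono}), taken over all of $B_r(x)$, is at most $C\varepsilon^{1/2}$. Since
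\[
\beta(\rho)\geq-\rho^{3-m}\int_{\partial B_\rho}\big(\abs Z^2+4\abs{\partial_ru}^2\big),
\]
each interval $(s,2s)$ with $s<R/2$ contains an admissible radius $\rho$ with $\beta(\rho)\geq-C\varepsilon^{1/2}$. By (\ref{mono}), $\mu(B_s(x))\leq C\varepsilon^{1/2}s^k$. This extends to all $x\in B_R(x_0)$ by density. Using (\ref{pointwise}) and the interior estimate again, we get (\ref{morrey}) if $\varepsilon$ is small. So $u$ is smooth near $x_0$.

By Vitali's covering lemma, the points which satisfy the smallness assumption for no $R$ form a set of finite $\mathcal H^k$ measure. The open set on which $u$ is smooth thus has an $\mathcal H^{m-1}$-null complement in $\Omega$, and so it is connected. On this set $u$ solves
\[
\triangle^2u=-\big(\abs{\triangle u}^2+2\abs{\nabla^2u}^2+4\nabla u\cdot\nabla\triangle u\big)u.
\]
Smooth solutions of analytic elliptic systems are analytic \cite{Mo}, and the proof is complete.
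\end{proof}

The following lemma creates a topological singularity in a prescribed ball, at an arbitrarily small cost.

\begin{lem}\label{lem:step}
Let $0\leq t<1$, and let $u$ be $t$-stable and almost analytic. Let $B\subset\Omega$ be a ball and $\varepsilon>0$. Then there are $t'\in(t,1)$ and a $t'$-stable, almost analytic map $u'$ such that
\[
\LL(u',u)\leq\varepsilon\qquad\mbox{and}\qquad S(u')\neq0\mbox{ in }B.
\]
\end{lem}

\begin{proof}
After shrinking $B$ and choosing coordinates, we may assume that $B=B_r(0)$, that $u$ is smooth on $B$, and that $\nabla_yu(0)\neq0$. Let $\phi$ attain $E(1)$, and choose $R$ by Lemma \ref{lem:sign}. If the radius $\ell<r/4$ of $D$ is small, then $b>0$ on $\overline D$. For small $\eta$, Lemma \ref{lem:dipole} and (\ref{charge}) give a map $v$ with
\[
S(v)=S(u)+\partial[D],\qquad\HH(v)<\HH(u)+E(1)\abs D.
\]
Since the inequality is strict, there are $t'\in(\frac{1+t}2,1)$ and $\delta>0$ such that
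\[
\HH(v)+2\delta<\HH(u)+t'E(1)\abs D.
\]
By Lemma \ref{lem:density}, choose $v'\in\mathcal R$ with $\LL(v,v')<\delta$. Let $u'$ minimize $\HH+t'\LL(\cdot,v')$. By Proposition \ref{prop:reg}, $u'$ is $t'$-stable and almost analytic. Comparison with $v$ gives
\begin{equation}\label{gain}
\HH(u')+t'\LL(u',v)\leq\HH(v)+2\delta<\HH(u)+t'E(1)\abs D.
\end{equation}
On the other hand, $u$ is $t$-stable and $\LL(u,v)\leq E(1)\abs D$, so
\[
\HH(u)\leq\HH(u')+t\LL(u',v)+tE(1)\abs D.
\]
Combining these inequalities, we find
\begin{equation}\label{close}
\LL(u',v)\leq\frac{4E(1)\abs D}{1-t}.
\end{equation}
In particular, $\LL(u',u)\leq\varepsilon$ if $\ell$ was chosen small enough.

Suppose that $S(u')=0$ in $B$. Let $T$ be optimal for $\LL(v,u')$, so that $\partial T=\partial[D]$ in $B$. By optimality, the varifold $E(\theta)\mathcal H^k\llcorner M$ is stationary in $B\setminus\partial D$. Its density is at least $E(1)$ almost everywhere. If $\spt T$ met $\partial B_{r/2}$, the monotonicity formula for varifolds would give $\MM_E(T)\geq c(m)r^k$. This contradicts (\ref{close}) when $\ell$ is small in terms of $r$ and $t$.

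Therefore $T=T_1+T_2$, with $T_1$ supported in $B_{r/2}$ and $T_2$ supported outside $\overline{B_{r/2}}$. We have $\partial T_1=\partial[D]$ and $\partial T_2=S(u)-S(u')$. By (\ref{disc}),
\[
\LL(u',v)\geq E(1)\abs D+\LL(u',u).
\]
Inserting this in (\ref{gain}) gives $\HH(u')+t'\LL(u',u)<\HH(u)$. This contradicts the $t$-stability of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Enumerate the balls in $\Omega$ with rational centers and radii as $B^2,B^3,\dots$. Let $u_1$ minimize $\HH$ in $W^{2,2}_{u_0}$. By Proposition \ref{prop:reg}, it is almost analytic and $t_1$-stable with $t_1=0$. Put $\kappa_1=\varepsilon$.

Suppose that $u_n$, $t_n<1$ and $\kappa_n>0$ have been chosen for $n\leq j$. Lemma \ref{lem:step} gives $t_{j+1}<1$ and a $t_{j+1}$-stable, almost analytic map $u_{j+1}$ such that $S(u_{j+1})\neq0$ in $B^{j+1}$ and
\[
\LL(u_{j+1},u_j)\leq2^{-j-1}\min_{n\leq j}\kappa_n(1-t_n).
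\]
For every test form $\alpha$ we have $\abs{(S(w)-S(w'))(\alpha)}\leq C\|d\alpha\|_{L^\infty}\LL(w,w')$. So we can choose $\kappa_{j+1}\in(0,2^{-j})$ such that
\begin{equation}\label{persist}
\LL(w,u_{j+1})\leq\kappa_{j+1}\quad\Longrightarrow\quad S(w)\neq0\mbox{ in }B^{j+1}.
\end{equation}
This completes the inductive construction. For $j>n$, the triangle inequality and the stability of $u_j$ give
\begin{equation}\label{tails}
\LL(u_j,u_n)\leq\tfrac12\kappa_n(1-t_n),\qquad\HH(u_j)\leq\HH(u_n)+\tfrac12\kappa_n(1-t_n).
\end{equation}
Hence a subsequence of $u_j$ converges weakly to some $u\in W^{2,2}_{u_0}$, and $\HH(u)\leq\HH(u_1)+\varepsilon$.

We must show that no singularity is lost in the limit. By Proposition \ref{prop:lsc}, (\ref{tails}) and the stability of $u_n$,
\[
\HH(u)+\LL(u,u_n)\leq\HH(u_n)+\kappa_n(1-t_n)\leq\HH(u)+t_n\LL(u,u_n)+\kappa_n(1-t_n).
\]
Thus $\LL(u,u_n)\leq\kappa_n$ for every $n$. By (\ref{persist}), $S(u)\neq0$ in every ball of $\Omega$. Since $\kappa_n\to0$, we also have, for each $w\in W^{2,2}_{u_0}$ and along the subsequence,
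\[
\HH(u)\leq\liminf\HH(u_n)\leq\HH(w)+\lim\LL(w,u_n)=\HH(w)+\LL(w,u).
\]
So $u$ is $1$-stable, and it is weakly biharmonic by Lemma \ref{lem:weak}.

Suppose that the essential range of $u$ on some ball $B$ omits a point of $S^4$. On a neighborhood of this compact range we can write $\omega=d\gamma$, with $\gamma$ a smooth $3$-form on $S^4$. Then $u^*\omega=d(u^*\gamma)$ in $B$, so $S(u)=0$ in $B$, which is a contradiction. Therefore the essential range of $u$ on every ball is $S^4$. In particular, every representative of $u$ is discontinuous at each point of $\overline\Omega$.

Finally, $\HH(u)>\min\HH$, because minimizers are almost analytic. Letting $\varepsilon\to0$, we obtain infinitely many distinct solutions.
\end{proof}

\end{document}
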